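# Unfolding and the discrete series conjecture for spherical varieties over a local field

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Plancherel formula of Sakellaridis and Venkatesh expresses the spectrum of a spherical variety through the discrete spectra of its boundary degenerations. Their Discrete Series Conjecture predicts that each of these consists of families $\mathrm{Ind}_P^G(\sigma\otimes\chi)$, where $P$ is fixed and $\chi$ runs through a fixed torus of unramified characters.

We prove this conjecture for every quasi-affine spherical homogeneous space $X$ of a reductive group $G$ over a local field of characteristic zero. The group need not be split, $X$ need not be wavefront, and the field may be archimedean.

The conjecture follows from a theorem on the whole spectrum: $L^2(X)$ is parabolically induced from $L^2(Y)$, where $Y$ is an explicit spherical variety of a Levi subgroup, although $X$ itself is in general not an induced variety.

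**Classification** 22E50, 22E46, 14M27

## 1 Introduction

Let $F$ be a local field of characteristic zero, $\mathbf G$ a connected reductive $F$-group and $\mathbf X$ a quasi-affine spherical homogeneous space of $\mathbf G$. Let $\mathbf Z$ be a split torus of $\mathbf G$-automorphisms of $\mathbf X$, for instance the maximal one. Write $G,X,Z$ for the sets of $F$-points. The space $L^2(X)$ is the direct integral of spaces $L^2(X,\omega)$ indexed by the unitary characters $\omega$ of $Z$. The integral of their discrete parts is the discrete spectrum $L^2(X)_{disc}$.

Sakellaridis and Venkatesh [SV] decompose $L^2(X)$ into the discrete spectra of the boundary degenerations of $X$, when $F$ is $p$-adic, $\mathbf G$ is split and $\mathbf X$ is wavefront. To do so they need to know how $L^2(X,\omega)_{disc}$ varies with $\omega$. Their Discrete Series Conjecture ([SV], Conjecture 9.4.6) asserts that $L^2(X)_{disc}$ is exhausted by countably many families $\mathrm{Ind}_P^G(\sigma\otimes\chi)$. Here $P$ is a single parabolic subgroup, and $\chi$ describes the unitary part of a single torus of unramified characters, isogenous to the torus of unramified characters of $Z$.

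The conjecture is immediate when $\omega$ can be moved by multiplying functions by characters of $G$, and for varieties parabolically induced from this situation. The boundary degenerations of a symmetric space are of this kind. Delorme [D1] uses this in his Plancherel formula for $p$-adic symmetric spaces, and he raises the question of spherical varieties of general reductive groups. Further examples are treated individually in [SV], Section 9.5. The general statement still appears as a conjecture in the survey [BP]. Over $\mathbb R$, analogues of it are hypotheses of the scattering theorems of [D2], [D3], while [KKOS] proves that the real parts of the infinitesimal characters of the discrete spectrum lie in a lattice.

The difficulty is that $\mathbf X$ may have automorphisms which come neither from the center of $\mathbf G$ nor from a fibration over a flag variety. We find $P$ in the cotangent bundle instead. The stabilizer in $\mathbf G\times\mathbf Z$ of a general covector at $x\in X$ contains a canonical torus $\mathbf T$ isogenous to $\mathbf Z$. Let $\mathbf M\times\mathbf Z$ be its centralizer, and put $\mathbf Y=\mathbf Mx$. This is a spherical variety of the Levi subgroup $\mathbf M$. To $\mathbf T$ is also attached a group $D$ of unitary unramified characters $\chi$ of $M\times Z$. Restriction to $Z$, written $\chi\mapsto\chi_Z$, maps $D$ with finite kernel onto the group of unitary unramified characters of $Z$. Let $i_M^G$ denote unitary parabolic induction.

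**Theorem (Induction)** (cf. Theorem 1). *For every unitary character $\omega$ of $Z$ and every $\chi\in D$,*
$$L^2(X,\omega\chi_Z)\simeq i_M^G\big(L^2(Y,\omega)\otimes\chi\big).$$
*In particular $L^2(X)\simeq i_M^GL^2(Y)$ as unitary representations of $G\times Z$.*

**Theorem (Discrete series)** (cf. Theorem 3). *If $L^2(Y,\omega)_{disc}=\bigoplus_j\sigma_j$, then for every $\chi\in D$,*
$$L^2(X,\omega\chi_Z)_{disc}\simeq\bigoplus_j i_M^G(\sigma_j\otimes\chi).$$
*Hence the Discrete Series Conjecture holds.*

This gives more than was conjectured. The inducing representations are identified as the discrete series of $Y$, and no exceptional set of characters has to be removed. Both theorems allow a twist of Whittaker type. They also hold for non-spherical $\mathbf X$ when $\mathbf Z$ consists of central automorphisms in the sense of Knop [K3]. This covers the twisted discrete series of all unimodular real spherical spaces. We do not classify the $\sigma_j$, and we do not treat fields of positive characteristic.

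For the proof we consider pairs $(\mathbf S,\psi)$ made of a subgroup of $\mathbf G\times\mathbf Z$ and an additive character of it. The Induction Theorem makes sense for a class of pairs which we call good. It rests on three lemmas.

**First Key Lemma.** *Fourier transform along a suitable unipotent subgroup replaces a good pair by a family of good pairs. The theorem for the new pairs implies it for the old one.*

**Second Key Lemma.** *For a good pair which is parabolically induced, the theorem follows from the case of the Levi subgroup.*

**Third Key Lemma.** *If the theorem is not evident for a good pair, a noncentral cocharacter indicates how to apply one of the preceding lemmas.*

The process stops because a nilpotent orbit attached to the pair grows.

The Fourier transform in question is the unfolding of [SV], Section 9.5, an instance of Mackey's method. The deformation of gradings which governs it is due to Gomez, Gourevitch and Sahi [GGS]. The induction on nilpotent orbits follows the reduction of Fourier coefficients in [GGKPS]. The description of general covectors is Knop's [K1], [K2]. We add two observations. The deformation can carry along an arbitrary subgroup with a character. And the torus $\mathbf T$ survives every step, so that the unfolding can be performed in $\mathbf G$ and in $\mathbf M$ simultaneously.

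## 2 Notations

Fix an algebraic closure $\bar F$ and a nontrivial unitary character $\mathbf e$ of $F$. Bold letters denote algebraic groups and varieties, identified with their $\bar F$-points. Light letters denote $F$-points and gothic letters Lie algebras. Subgroups may be disconnected, and $\mathbf S^0$ is the identity component of $\mathbf S$. Stabilizers are indicated by subscripts.

For a subgroup $\mathbf L$ of $\mathbf G$, put $\tilde{\mathbf L}=\mathbf L\times\mathbf Z$. Let $(\,,)$ be the trace form on $\mathfrak g$ of a faithful $F$-representation. It is nondegenerate on the Lie algebra of any reductive subgroup. It is rational and positive definite on the cocharacters of any torus. Levi subgroups carry the restricted form. We identify $\tilde{\mathfrak g}^*$ with $\mathfrak g\oplus\mathfrak z^*$, and call an element semisimple if its first component is.

Induction is always unitary, and Hilbert spaces are separable. We use the following standard facts.

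**(2.1)** Induction can be performed in stages and commutes with direct integrals [M]. Two measurable fields of representations which are equivalent almost everywhere have equivalent integrals ([Di], Section 8.2).

**(2.2)** For a Levi $F$-subgroup $\mathbf M$ of a parabolic $F$-subgroup $\mathbf P$, and a unitary representation $\mathcal K$ of $\tilde M$, the class of $i_M^G\mathcal K:=\mathrm{Ind}_{\tilde P}^{\tilde G}\mathcal K$ does not depend on $\mathbf P$. For irreducible $\mathcal K$ this follows from the formula for induced characters. The general case follows by (2.1).

Let $\mathbf X$ be a quasi-affine homogeneous $\mathbf G$-variety over $F$ with $X\neq\emptyset$. Let the split torus $\mathbf Z$ act faithfully, hence freely, by $\mathbf G$-automorphisms. Let $\mathbf B$ be a Borel subgroup over $\bar F$. We work under either of the following hypotheses.

**(A)** $\mathbf X$ is spherical, that is, $\mathbf B$ has an open orbit. It is endowed with a $\tilde{\mathbf G}$-equivariant $\mathbb G_a$-torsor, possibly trivial.

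**(B)** $\mathbf Z$ acts trivially on $\bar F(\mathbf X)^{\mathbf B}$, and the torsor is trivial.

The stabilizer $\tilde{\mathbf G}_x$ of a point acts on the fiber of the torsor by a homomorphism $\psi_x$ to $\mathbb G_a$. The group $\tilde G$ has finitely many orbits in $X$. With $x$ running through representatives of them, we put
$$L^2(X)=\bigoplus_x\mathrm{Ind}_{\tilde G_x}^{\tilde G}(\mathbf e\circ\psi_x),\qquad L^2(X,\omega)=\bigoplus_x\mathrm{Ind}_{\tilde G_xZ}^{\tilde G}\big((\mathbf e\circ\psi_x)\,\omega\big).\tag{2.3}$$
These are spaces of half-densities, so no invariant measure is required. One has $L^2(X)=\int^\oplus L^2(X,\omega)\,d\omega$. We write $L^2(X,\omega)_{disc}$ for the closed span of the irreducible subrepresentations, and $L^2(X)_{disc}$ for the integral of these spaces.

## 3 Adapted tori and the variety $Y$

### 3.1 Lifts of $Z$

A *lift* is a subtorus of $\tilde{\mathbf G}$ whose projection to $\mathbf Z$ is an isogeny. A lift defined over $F$ is split. Since conjugation does not change the projection to $\mathbf Z$, an element which normalizes a lift centralizes it.

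**Lemma 1.** *(i) Let $\mathbf R\subset\tilde{\mathbf G}$ be a reductive subgroup projecting onto $\mathbf Z$. Then*
$$\{(k,z)\in\mathfrak r\mid k\perp\mathfrak r\cap\mathfrak g\}$$
*is the Lie algebra of a lift $\mathbf T(\mathbf R)$, which is central in $\mathbf R$.*

*(ii) Let $(\mathbf T_v)$ be lifts contained in a subgroup $\mathbf S$, whose Lie algebras depend regularly on a point $v$ of an irreducible variety. Then they are all conjugate under $\mathbf S^0$.*

*(iii) Let $\mathbf S$ be an $F$-subgroup. Two lifts in $\mathbf S$ which are defined over $F$ and conjugate under $\mathbf S^0$ are conjugate under $\mathbf S^0(F)$.*

*Proof.* (i) The group $\mathbf R\cap\mathbf G$ is reductive, so the given space projects isomorphically onto $\mathfrak z$. It is stable under $\mathbf R$, hence fixed pointwise. In the Lie algebra of the connected center of $\mathbf R^0$, it is the orthogonal of the part contained in $\mathfrak g$. It is thus defined by rational equations, and is the Lie algebra of a torus.

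(ii) Choose $z_0\in\mathfrak z$ outside the Lie algebras of all proper subtori of $\mathbf Z$. Let $k_v\in\mathfrak t_v$ lie above $z_0$. It depends regularly on $v$, and $\mathbf T_v$ is the smallest algebraic group whose Lie algebra contains it.

A maximal torus of $\mathbf S$ has countably many subtori. So the $k_v$ lie in countably many $\mathbf S^0$-classes. These classes are semisimple, hence closed ([B], Theorem 9.2). As $\bar F$ is uncountable, an irreducible variety is not a countable union of proper closed subsets. Hence only one class occurs.

(iii) By Mostow's theorem on Levi decompositions, we may conjugate both lifts rationally into one Levi factor of $\mathbf S^0$. So assume that $\mathbf S$ is connected and reductive. Write $\mathbf T'=g\mathbf Tg^{-1}$. Choose a cocharacter $c$ of $\mathbf T$ with the same centralizer as $\mathbf T$. Both $c$ and $gcg^{-1}$ are defined over $F$.

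Each of them defines a parabolic $F$-subgroup of $\mathbf S$ together with a Levi factor. These two data are conjugate under $g$, hence under some $\gamma\in S$ ([B], Section 20). Then $\gamma^{-1}g$ lies in the Levi factor defined by $c$, so it centralizes $\mathbf T$. ∎

Let $\mathbf T$ be a lift over $F$ with $\mathbf T\cap\mathbf Z=1$. Its centralizer is $\tilde{\mathbf M}$, where $\mathbf M$ is a Levi factor of a parabolic $F$-subgroup of $\mathbf G$. Write $\mathfrak t=\{(\kappa z,z)\mid z\in\mathfrak z\}$. The map $\kappa$ is injective. Let $\Lambda$ be the group of characters $\delta$ of $\tilde{\mathbf M}$ such that, for some $k\in\kappa(\mathfrak z)$,
$$d\delta(m,z)=(k,\,m-\kappa z),\qquad m\in\mathfrak m,\ z\in\mathfrak z.\tag{3.1}$$
If $k$ is the image under $\kappa$ of a cocharacter of $\mathbf Z$, a multiple of the right side is the differential of a character. By positivity of the form, restriction identifies $\Lambda$ with a subgroup of finite index in the character group of $\mathbf Z$. In particular the elements of $\Lambda$ are defined over $F$. Restriction to $\mathbf M$ is injective as well.

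We denote by $D$ the group of characters $\prod_j|\delta_j|^{it_j}$ of $\tilde M$, with $\delta_j\in\Lambda$ and $t_j\in\mathbb R$. Its restriction maps to $M$ and to $Z$ have finite kernels. The second one is onto the group of unitary unramified characters of $Z$.

### 3.2 Good pairs

A *pair* $(\mathbf S,\psi)$ consists of an $F$-subgroup $\mathbf S\subset\tilde{\mathbf G}$ with $\mathbf S\cap\mathbf Z=1$ and an $F$-homomorphism $\psi:\mathbf S\to\mathbb G_a$. We also write $\psi$ for the differential. Put
$$\mathcal H_G(\mathbf S,\psi,\omega)=\mathrm{Ind}_{SZ}^{\tilde G}\big((\mathbf e\circ\psi)\,\omega\big),\qquad \Sigma=\{\xi\in\tilde{\mathfrak g}^*\mid \xi|_{\mathfrak s}=\psi\}.$$
The affine space $\Sigma$ is stable under $\mathbf S$.

**Definition 1.** A point $\xi\in\Sigma$ is *good* if it is semisimple, $[\mathfrak g_\xi,\mathfrak g_\xi]\subset\mathfrak s_\xi$, and $\mathfrak s_\xi$ projects onto $\mathfrak z$. The pair is *good* if a dense open subset of $\Sigma$ consists of good points.

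If $\xi$ is good, $\mathbf S_\xi$ lies between the reductive group $\tilde{\mathbf G}_\xi$ and its derived group. It is therefore reductive, and we put $\mathbf T_\xi=\mathbf T(\mathbf S_\xi)$.

For a good pair, $\Sigma^\circ$ denotes a dense open $\mathbf S$-stable $F$-subvariety of good points on which $\dim\mathfrak s_\xi$ is constant. We may shrink it at will. On $\Sigma^\circ$, the space $\mathfrak t_\xi$ depends regularly on $\xi$. By Lemma 1 (ii), the tori $\mathbf T_\xi$, $\xi\in\Sigma^\circ$, form one $\mathbf S^0$-conjugacy class.

**Definition 2.** A torus is *adapted* to $(\mathbf S,\psi)$ if it belongs to this class and is defined over $F$.

A superscript $\mathbf T$ will denote fixed points. Thus $\mathbf S^{\mathbf T}=\mathbf S\cap\tilde{\mathbf M}$.

**Lemma 2.** *(i) Adapted tori exist, and they are conjugate under $S$.*

*(ii) Let $\mathbf T$ be adapted. A point $\xi\in\Sigma^\circ$ is fixed by $\mathbf T$ if and only if $\mathbf T_\xi=\mathbf T$.*

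*Proof.* (i) Take $\mathbf T_\xi$ with $\xi\in\Sigma^\circ(F)$, and use Lemma 1 (iii).

(ii) One implication is clear. The set $\Sigma^\circ\cap\Sigma^{\mathbf T}$ is open in an affine space, and contains a point $\xi_0$ with $\mathbf T_{\xi_0}=\mathbf T$. For $\xi$ in this set, $\mathbf T_\xi$ is central in $\mathbf S_\xi\supset\mathbf T$, so it lies in $\mathbf S^{\mathbf T}$. By Lemma 1 (ii) it is conjugate to $\mathbf T$ under $\mathbf S^{\mathbf T}$. Hence it equals $\mathbf T$. ∎

### 3.3 The pairs attached to $X$

**Lemma 3.** *For $x\in X$, the pair $(\mathbf S,\psi)=(\tilde{\mathbf G}_x,\psi_x)$ is good.*

*Proof.* Assume (A), and choose $\mathbf B$ so that $\mathbf Bx$ is open. This orbit is stable under $\mathbf Z$. Its stabilizer in $\tilde{\mathbf G}$ is a parabolic subgroup $\tilde{\mathbf Q}$. The local structure theorem [BLV] gives a Levi decomposition $\mathbf Q=\mathbf L\mathbf U$ with
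$$[\mathbf L,\mathbf L]\subset\mathbf L_0:=\tilde{\mathbf Q}\cap\mathbf S\subset\tilde{\mathbf L}.$$
Since $\mathbf Zx\subset\mathbf Bx$, the group $\mathbf L_0$ projects onto $\mathbf Z$. Put $\mathfrak a^*=(\tilde{\mathfrak l}/\mathfrak l_0)^*$. As $\mathbf X$ is quasi-affine, a general $\lambda\in\mathfrak a^*$ has centralizer $\tilde{\mathbf L}$ ([K2], Section 3).

We have $\tilde{\mathfrak g}=\tilde{\mathfrak q}+\mathfrak s$, and $\psi$ is trivial on the reductive group $\mathbf L_0$. So there is a unique $\xi_\lambda\in\Sigma$ which restricts to $\lambda$ on $\tilde{\mathfrak q}$. By uniqueness it is fixed by $\mathbf L_0$. It lies in $\lambda+\mathfrak u$, so for general $\lambda$ it is $\mathbf U$-conjugate to $\lambda$. Then $\xi_\lambda$ is semisimple, and its centralizer is a Levi factor of $\tilde{\mathbf Q}$ containing $\mathbf L_0$. Hence $\mathbf S_{\xi_\lambda}=\mathbf L_0$, and $\xi_\lambda$ is good.

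The orbit $\mathbf S\xi_\lambda$ has dimension $\dim\mathbf S-\dim\mathbf L_0=\dim\mathbf U$, and it determines $\lambda$ up to finitely many choices. So these orbits fill a constructible set of dimension
$$\dim\mathbf U+\dim\mathfrak a^*=\dim\mathbf X=\dim\Sigma.$$
This proves the lemma in case (A).

Assume (B). Let $\Xi$ be the group of weights of the $\tilde{\mathbf B}$-eigenfunctions in $\bar F(\mathbf X)$. Let $\tilde{\mathbf L}$ be the Levi subgroup whose roots are those orthogonal to $\Xi$, and let $\mathbf L_0\subset\tilde{\mathbf L}$ be the common kernel of $\Xi$. For quasi-affine $\mathbf X$, Knop proves that a general covector has a semisimple moment, and that the centralizer of the moment and the stabilizer of the covector are simultaneously conjugate to $\tilde{\mathbf L}$ and $\mathbf L_0$ ([K1], Section 8; [K2], Section 3).

If $\mathbf L_0$ did not project onto $\mathbf Z$, then $\Xi$ would contain a nontrivial character of $\mathbf Z$. The corresponding eigenfunction would contradict (B). ∎

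Fix $x_0\in X$ and a torus $\mathbf T$ adapted to the pair at $x_0$. Let $\mathbf M$ and $D$ be attached to $\mathbf T$. Since $\tilde{\mathbf M}=\mathbf M\mathbf T$, we may define
$$\mathbf Y=\mathbf Mx_0=\tilde{\mathbf M}x_0.$$
We restrict the torsor to $\mathbf Y$, and define $L^2(Y)$ and $L^2(Y,\omega)$ as in (2.3).

**Proposition 1.** *(i) The torus $\mathbf T$ is adapted at every point of $Y$. Every $\tilde G$-orbit in $X$ meets $Y$ in exactly one $\tilde M$-orbit.*

*(ii) If $\mathbf X$ is spherical, $\mathbf Y$ is a spherical $\mathbf M$-variety.*

*Proof.* (i) The first assertion follows by conjugating by $\mathbf M$.

A torus adapted at $x\in X$ is conjugate to $\mathbf T$ under $\tilde{\mathbf G}$, hence under $\tilde G$ by Lemma 1 (iii). Translating $x$, we may assume that it is $\mathbf T$. Write $x=gx_0$ with $g\in\tilde{\mathbf G}$. Then $g^{-1}\mathbf Tg$ is conjugate to $\mathbf T$ under $\tilde{\mathbf G}_{x_0}$. So $g\in\tilde{\mathbf M}\tilde{\mathbf G}_{x_0}$, and $x\in Y$.

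If $x$ and $gx$ lie in $Y$, with $g\in\tilde G$, both $\mathbf T$ and $g^{-1}\mathbf Tg$ are adapted at $x$. Lemma 2 (i) gives $g\in\tilde M\tilde G_x$.

(ii) Choose $\mathbf B$ with $\mathbf T\subset\tilde{\mathbf B}$. It has finitely many orbits in $\mathbf X$. In a homogeneous space, the fixed points of a torus form finitely many orbits of its centralizer. So $\tilde{\mathbf B}\cap\tilde{\mathbf M}=(\mathbf B\cap\mathbf M)\mathbf T$ has finitely many orbits in $\mathbf Y$, on which $\mathbf T$ acts trivially. ∎

**Remark 1.** Assume that $\mathbf G$ is split, $\mathbf X$ is spherical with trivial torsor, and $\mathbf Z$ is maximal. The proof of Lemma 3 identifies $\kappa(\mathfrak z)$ with the space of invariants of the little Weyl group. So $D$ is isogenous to the maximal compact subgroup of the connected center of the dual group of $\mathbf X$, and $\mathbf M$ is dual to the centralizer of this torus.

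### 3.4 Statement of Theorem 1

**Theorem 1.** *Assume (A) or (B). For every unitary character $\omega$ of $Z$ and every $\chi\in D$,*
$$L^2(X,\omega\chi_Z)\simeq i_M^G\big(L^2(Y,\omega)\otimes\chi\big).$$
*Moreover $L^2(X)\simeq i_M^GL^2(Y)$ as representations of $G\times Z$.*

*First reduction.* The last assertion follows from the first, with $\chi=1$, by (2.1). By (2.3), Lemma 3 and Proposition 1 (i), the first assertion follows from the next theorem.

**Theorem 2.** *Let $(\mathbf S,\psi)$ be a good pair and $\mathbf T$ an adapted torus. Let $\mathbf M$ and $D$ be attached to $\mathbf T$. For all $\omega$ and all $\chi\in D$,*
$$\mathcal H_G(\mathbf S,\psi,\omega\chi_Z)\simeq i_M^G\big(\mathcal H_M(\mathbf S^{\mathbf T},\psi,\omega)\otimes\chi\big).\tag{3.2}$$

By Lemma 2 (i), it suffices to prove this for one adapted torus. We may also replace the pair by a $G$-conjugate. The proof ends in Section 5.3. One case is evident.

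**Lemma 4.** *Theorem 2 holds if $\mathbf S$ contains a lift $\mathbf T$ over $F$ which is central in $\tilde{\mathbf G}$ and satisfies $\kappa(\mathfrak z)\perp\mathfrak s\cap\mathfrak g$.*

*Proof.* Such a torus lies in every $\mathbf S_\xi$, and equals $\mathbf T_\xi$ when $\xi$ is good. So it is adapted, and $\mathbf M=\mathbf G$. The forms (3.1) vanish on $\mathfrak s=\mathfrak t+(\mathfrak s\cap\mathfrak g)$. Thus each $\delta\in\Lambda$ has finite order on $\mathbf S$, and $\chi$ is trivial on $S$. Multiplication of functions by this character gives (3.2). ∎

## 4 Two operations on pairs

### 4.1 Fourier transform

Let $(\mathbf S,\psi)$ be a pair. Let $\mathbf N\subset\mathbf G$ be a unipotent $F$-subgroup such that
$$\mathbf S\text{ normalizes }\mathbf N,\qquad[\mathbf N,\mathbf N]\subset\ker\psi\subset\mathbf S.\tag{4.1}$$
The group $\mathbf S$ acts on the affine space
$$\mathcal A=\{a\in\mathfrak n^*\mid a=\psi\text{ on }\mathfrak n\cap\mathfrak s\}.$$
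Each $a\in\mathcal A$ defines a homomorphism $\mathbf N\to\mathbb G_a$. For $a\in\mathcal A(F)$, put
$$\mathbf S[a]=\mathbf S_a\mathbf N,\qquad\psi[a](sn)=\psi(s)+a(n).$$
This is a pair. Indeed, if $z=sn$ lies in $\mathbf Z$, then $z$ is the semisimple part of $s$, so $z\in\mathbf S\cap\mathbf Z=1$. The group of $F$-points of $\mathbf S[a]$ is $S_aN$, because $\mathbf S_a\cap\mathbf N$ is unipotent.

The $S$-orbits in $\mathcal A(F)$ are locally closed, so they form a standard Borel space. We give it the image of the Lebesgue measure class.

**Lemma 5.** *One has*
$$\mathcal H_G(\mathbf S,\psi,\omega)\simeq\int^\oplus_{S\backslash\mathcal A(F)}\mathcal H_G(\mathbf S[a],\psi[a],\omega)\,da.$$

*Proof.* Realize the representation induced from $SZ$ to $SNZ$ on functions $f$ on $N$ with $f(nm)=\mathbf e(-\psi(m))f(n)$ for $m\in N\cap S$. The quotient $N/(N\cap S)$ is a vector space. The Fourier transform
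$$\hat f(a)=\int_{N/(N\cap S)}f(n)\,\mathbf e(a(n))\,dn$$
identifies this space of functions with $L^2(\mathcal A(F))$.

There $n\in N$ acts by multiplication by $\mathbf e(a(n))$, and $Z$ acts by $\omega$. An element $s\in S$ acts by $\mathbf e(\psi(s))$ times its natural action on half-densities. Disintegrate Lebesgue measure along the $S$-orbits. The orbit of $a$ carries the representation induced from the character $(\mathbf e\circ\psi[a])\,\omega$ of $S_aNZ$. It remains to induce to $\tilde G$. ∎

**Lemma 6 (First Key Lemma).** *Let $(\mathbf S,\psi)$ be good, and assume (4.1). There is a dense open subset $\mathcal A^\circ$ of $\mathcal A$ such that $(\mathbf S[a],\psi[a])$ is good for all $a\in\mathcal A^\circ(F)$. If Theorem 2 holds for these pairs, it holds for $(\mathbf S,\psi)$.*

*Proof.* Let $\mathbf T$ be adapted. Restriction $p:\Sigma\to\mathcal A$ is a surjective affine map, and so is $\Sigma^{\mathbf T}\to\mathcal A^{\mathbf T}$. Every point of $\Sigma^\circ$ is conjugate to a point fixed by $\mathbf T$. So the action map $\mathbf S\times\mathcal A^{\mathbf T}\to\mathcal A$ is dominant.

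Shrink $\Sigma^\circ$ so that $\mathcal A^\circ:=p(\Sigma^\circ)$ consists of regular values of this map, and of points where $\dim\mathfrak s_a$ is minimal. Put
$$\mathcal B=p(\Sigma^\circ\cap\Sigma^{\mathbf T}).$$
This is a dense open subset of $\mathcal A^{\mathbf T}$, stable under $\mathbf S^{\mathbf T}$.

*Step 1: the new pairs are good.* Fix $a\in\mathcal A^\circ(F)$. Let $\Sigma[a]$ be the affine space attached to the new pair. It contains $p^{-1}(a)$.

Let $\xi\in\Sigma[a]$ and $u\in\mathfrak n$. Acting by $\exp u$ adds to $\xi|_{\mathfrak s}$ the form $v\mapsto-a([u,v])$, since the higher brackets lie in $[\mathfrak n,\mathfrak n]$. As $u$ varies, these forms describe the annihilator of $\mathfrak s_a$ in $\mathfrak s^*$. Hence
$$\Sigma[a]=\mathbf N\cdot p^{-1}(a).\tag{4.2}$$

Let $\mathfrak n'=\{u\in\mathfrak n\mid a([u,\mathfrak s])=0\}$. It contains $\mathfrak n\cap\mathfrak s$, so it is the Lie algebra of a subgroup $\mathbf N'$, which is normalized by $\mathbf S_a$. We claim that
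$$[\mathfrak s_a,\mathfrak n']\subset\mathfrak n\cap\mathfrak s.\tag{4.3}$$
Let $v\in\mathfrak s_a$ and $b\in(\mathfrak n/\mathfrak n\cap\mathfrak s)^*$. The dimension of the stabilizers is constant near $a$. So $v$ extends to a regular family $v(t)\in\mathfrak s_{a+tb}$. Differentiating at $t=0$ gives $v\cdot b\in\mathfrak s\cdot a$. Therefore $v\cdot b$ vanishes on $\mathfrak n'$. As $b$ is arbitrary, (4.3) follows. Consequently $\mathbf S_a^0$ is normal in $\mathbf S_a^0\mathbf N'$, with unipotent quotient.

Now let $\xi\in\Sigma^\circ\cap p^{-1}(a)$. We show that
$$\mathfrak s[a]_\xi=\mathfrak s_\xi.\tag{4.4}$$
The group $\mathbf S[a]_\xi$ lies between $\mathbf S_\xi$ and $\tilde{\mathbf G}_\xi$, so it is reductive. Suppose that $v+u$ annihilates $\xi$, with $v\in\mathfrak s_a$ and $u\in\mathfrak n$. Restricting this relation to $\mathfrak s$ gives $u\in\mathfrak n'$. So the connected reductive group $\mathbf S[a]_\xi^0$ lies in $\mathbf S_a^0\mathbf N'$. Its image in the unipotent quotient is trivial. It is therefore contained in $\mathbf S_a^0$, which proves (4.4).

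By (4.2) and (4.4), the new pair is good. By Lemma 1 (ii), the tori $\mathbf T_\xi$, for $\xi\in\Sigma^\circ\cap p^{-1}(a)$, are conjugate under $\mathbf S_a^0$. Those defined over $F$ are therefore adapted to the new pair. By Lemma 2 (ii), it follows that $\mathbf T$ is adapted to $(\mathbf S[a],\psi[a])$ for all $a\in\mathcal B(F)$.

*Step 2: comparison of orbits.* We show that inclusion induces a bijection
$$S^{\mathbf T}\backslash\mathcal B(F)\longrightarrow S\backslash\mathcal A^\circ(F)\tag{4.5}$$
which preserves measure classes.

Given $a\in\mathcal A^\circ(F)$, choose $\xi\in\Sigma^\circ(F)$ above it. By Lemma 2 (i), some $s\in S$ conjugates $\mathbf T_\xi$ to $\mathbf T$. Then $sa\in\mathcal B(F)$. This proves surjectivity.

Suppose that $a$ and $sa$ lie in $\mathcal B(F)$, with $s\in S$. Then $\mathbf T$ and $s^{-1}\mathbf Ts$ are both of the form $\mathbf T_\xi$ with $\xi\in\Sigma^\circ\cap p^{-1}(a)$. By Step 1 and Lemma 1 (iii), they are conjugate under $S_a$. Hence $s\in S^{\mathbf T}S_a$. This proves injectivity.

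The map $S\times\mathcal B(F)\to\mathcal A^\circ(F)$ is a surjective submersion. So an $S$-stable Borel subset $E$ of $\mathcal A^\circ(F)$ is negligible if and only if its inverse image $S\times(E\cap\mathcal B(F))$ is. This proves the assertion on measures.

*Step 3: Fourier transform in $\mathbf M$.* The pair $(\mathbf S^{\mathbf T},\psi)$ for $\mathbf M$ and the group $\mathbf N^{\mathbf T}$ satisfy (4.1). The form $\psi$ vanishes on the nonzero weight spaces of $\mathbf T$. So the affine space attached to these data is $\mathcal A^{\mathbf T}$.

For $a\in\mathcal A^{\mathbf T}$, the variety $\mathbf S[a]/\mathbf S_a$ is the vector space $\mathbf N/(\mathbf N\cap\mathbf S)$. Its $\mathbf T$-fixed points come from $\mathbf N^{\mathbf T}$. Hence $\mathbf S[a]^{\mathbf T}=\mathbf S_a^{\mathbf T}\mathbf N^{\mathbf T}$. Lemma 5, applied in $\mathbf M$, now gives
$$\mathcal H_M(\mathbf S^{\mathbf T},\psi,\omega)\simeq\int^\oplus_{S^{\mathbf T}\backslash\mathcal B(F)}\mathcal H_M(\mathbf S[a]^{\mathbf T},\psi[a],\omega)\,da.$$
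Twist by $\chi$ and apply $i_M^G$. By hypothesis and Step 1, the integrand becomes $\mathcal H_G(\mathbf S[a],\psi[a],\omega\chi_Z)$. By (4.5), (2.1) and Lemma 5, the integral is then $\mathcal H_G(\mathbf S,\psi,\omega\chi_Z)$. ∎

### 4.2 Descent to a Levi subgroup

**Lemma 7 (Second Key Lemma).** *Let $(\mathbf S,\psi)$ be good. Let $\mathbf Q=\mathbf L\mathbf U$ be a parabolic $F$-subgroup of $\mathbf G$ with $\mathbf U\subset\ker\psi$ and $\mathbf S\subset\tilde{\mathbf Q}$. If Theorem 2 holds for all good pairs of $\mathbf L$, it holds for $(\mathbf S,\psi)$.*

*Proof.* We have $\mathbf S=\mathbf S'\mathbf U$, where $\mathbf S'=\mathbf S\cap\tilde{\mathbf L}$. If $\Sigma'\subset\tilde{\mathfrak l}^*$ is attached to $(\mathbf S',\psi)$, then $\Sigma=\Sigma'+\mathfrak u$. A semisimple element of $\mathfrak q$ is $\mathbf U$-conjugate to its projection to $\mathfrak l$. So $\Sigma^\circ$ meets $\Sigma'$.

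For $\xi$ in this intersection, $\mathbf U_\xi$ is a normal unipotent subgroup of the reductive group $\mathbf S_\xi$. It is therefore trivial, and $\mathfrak s_\xi=\mathfrak s'_\xi$. Thus $(\mathbf S',\psi)$ is good for $\mathbf L$, and a torus $\mathbf T$ adapted to it is adapted to $(\mathbf S,\psi)$.

Since $\mathbf T\subset\tilde{\mathbf L}$, the group $\mathbf Q\cap\mathbf M$ is parabolic in $\mathbf M$, with Levi factor $\mathbf L\cap\mathbf M$. Moreover $\mathbf S^{\mathbf T}=\mathbf S'^{\mathbf T}\mathbf U^{\mathbf T}$. The restriction of $\chi$ to $(L\cap M)\times Z$ belongs to the group $D$ for $\mathbf L$. By induction in stages, the hypothesis and (2.2), both sides of (3.2) are equivalent to
$$i_{L\cap M}^G\big(\mathcal H_{L\cap M}(\mathbf S'^{\mathbf T},\psi,\omega)\otimes\chi\big).\qquad ∎$$

## 5 End of proof of Theorem 2

### 5.1 Frames

An element $s\in\mathfrak g(F)$ is a *grading* if it is a rational multiple of the differential of an $F$-cocharacter. Let $\mathfrak g^s_r$ be the $r$-eigenspace of $\mathrm{ad}\,s$. Let $\mathbf P(s)=\mathbf L(s)\mathbf U(s)$ be the parabolic subgroup with Lie algebra $\mathfrak g^s_{\ge0}$, where $\mathbf L(s)$ is the centralizer of $s$. A sum of commuting gradings is a grading.

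**Definition 3.** A *frame* for $(\mathbf S,\psi)$ consists of a grading $s$ and an element $\varphi\in\mathfrak g^s_{-2}(F)$ such that
$$\exp\mathfrak g^s_{\ge2}\subset\mathbf S\subset\tilde{\mathbf P}(s),\qquad\psi=(\varphi,\cdot)\ \text{ on }\mathfrak g^s_{\ge2}.$$

Thus $(s,\varphi)$ is a Whittaker pair in the sense of [GGS]. Every pair has the frame $(0,0)$. Given a frame, let $\bar{\mathbf S}$ be the image of $\mathbf S$ in $\tilde{\mathbf L}(s)$. Since $\psi$ is invariant under conjugation by $\mathbf S$, the group $\bar{\mathbf S}$ fixes $\varphi$.

We call $h$ *neutral* for $\varphi$ if it is the semisimple element of an $\mathfrak{sl}_2$-triple over $F$ in which $\varphi$ has weight $-2$. For $\varphi=0$ we take $h=0$. By the graded Jacobson–Morozov theorem, there is a neutral element commuting with $s$.

Suppose that $s=h+ty$, where $t>0$ and $y$ is a grading commuting with $h$. The centralizer of $\varphi$ lies in $\mathbf P(-h)$, and $\mathbf P(-h)\cap\mathbf L(s)=\mathbf P(y)\cap\mathbf L(s)$. Hence
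$$s=h+ty,\ t>0\quad\Longrightarrow\quad\bar{\mathbf S}\subset\tilde{\mathbf P}(y).\tag{5.1}$$

### 5.2 Existence of a direction

**Definition 4.** Let $h$ be neutral for $\varphi$. Let $y$ be a grading which commutes with $h$ and $\varphi$ and is not central in $\mathfrak g$. Let $t_0\ge0$ be rational. A pair is *in position $t_0$* for $(\varphi,h,y)$ if $(h+t_0y,\varphi)$ is a frame for it and $\bar{\mathbf S}\subset\tilde{\mathbf P}(y)$.

**Lemma 8 (Third Key Lemma).** *A good pair with a frame $(s,\varphi)$ either satisfies the hypothesis of Lemma 4, or is in position $0$ or $1$ for some $(\varphi,h,y)$.*

*Proof.* Choose a neutral $h$ commuting with $s$. Then $s-h$ commutes with $h$ and $\varphi$. If it is not central, take $y=s-h$ and $t_0=1$, and apply (5.1).

Otherwise we may assume that $s=h$. The centralizer $\mathbf C$ of $h$ and $\varphi$ in $\mathbf G$ is reductive, and $\bar{\mathbf S}\subset\tilde{\mathbf C}$. We look for $y$ in $\mathfrak c$, with $t_0=0$.

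Suppose that the unipotent radical of $\bar{\mathbf S}$ is nontrivial. It lies in $\mathbf C^0$. The theorem of Borel and Tits [BT] attaches to it a proper parabolic $F$-subgroup $\mathbf P_1$ of $\mathbf C^0$, stable under every automorphism which preserves it. So $\bar{\mathbf S}$ normalizes $\mathbf P_1$.

Write $\mathbf P_1=\mathbf L_1\mathbf U_1$ over $F$. Let $y$ be the sum of the coroots attached to the roots in $\mathbf U_1$. This is a noncentral grading, fixed by every element of $\mathbf C$ which normalizes both $\mathbf P_1$ and $\mathbf L_1$. These elements, together with $\mathbf U_1$, generate the normalizer of $\mathbf P_1$ in $\mathbf C$. Hence $\bar{\mathbf S}\subset\tilde{\mathbf P}(y)$.

Suppose now that $\bar{\mathbf S}$ is reductive. It projects onto $\mathbf Z$, as the pair is good. Let $\mathbf T=\mathbf T(\bar{\mathbf S})$, a split torus which is central in $\bar{\mathbf S}$. If $\mathbf T$ is not central in $\tilde{\mathbf G}$, take for $y$ a noncentral cocharacter of its projection to $\mathbf G$.

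There remains the case where $\mathbf T$ is central in $\tilde{\mathbf G}$. For $\tau\in\mathbf T$, there is $u\in\mathbf U(s)$ with $\tau u\in\mathbf S$. The semisimple part of this element is $\tau$. So $\mathbf T\subset\mathbf S$. The space $\kappa(\mathfrak z)$ is orthogonal to $\bar{\mathfrak s}\cap\mathfrak g$ and to $\mathfrak g^s_{>0}$. It is therefore orthogonal to $\mathfrak s\cap\mathfrak g$, and Lemma 4 applies. ∎

### 5.3 The induction

We prove Theorem 2 by induction on $\dim\mathbf G$. For fixed $\mathbf G$, we prove it for all good pairs with a frame $(s,\varphi)$, by descending induction on the dimension of the orbit $\mathbf G\varphi$. By Lemmas 4 and 8, we may assume that the pair is in position $t_0$ for some $(\varphi,h,y)$.

Put $s_t=h+ty$ and $s=s_{t_0}$. The element $\varphi$ has weight $-2$ for every $s_t$. Call $t$ *critical* if
$$i+tj\in\{0,2\}$$
for some joint eigenvalue $(i,j)$ of $(\mathrm{ad}\,h,\mathrm{ad}\,y)$ with $j\ne0$. There are finitely many critical numbers, and they are rational. For fixed $(\varphi,h,y)$, we make a third induction, on the number of critical numbers greater than $t_0$.

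Let $t>t_0$ be rational, with no critical number in the open interval $(t_0,t)$. We claim that
$$\exp\mathfrak g^{s_t}_{>2}\subset\ker\psi,\qquad\mathbf S\subset\tilde{\mathbf P}(s_t).\tag{5.2}$$
If $i+tj>2$, then $i+t_0j\ge2$. So $\mathfrak g^{s_t}_{>2}$ lies in $\mathfrak g^s_{\ge2}$, and it is orthogonal to $\varphi$. This gives the first inclusion.

For the second, $\mathbf S$ lies in the connected group $(\tilde{\mathbf L}(s)\cap\tilde{\mathbf P}(y))\,\mathbf U(s)$. The eigenvalues $(i,j)$ in its Lie algebra satisfy either $i+t_0j>0$, or $i+t_0j=0$ and $j\ge0$. In both cases $i+tj\ge0$. This proves (5.2).

*First case: no critical number is greater than $t_0$.* Take $t$ large. Then
$$\mathbf U(y)\subset\exp\mathfrak g^{s_t}_{>2},\qquad\mathbf P(s_t)\subset\mathbf P(y).$$
By (5.2), Lemma 7 applies to $\mathbf P(y)$. This subgroup is proper, as $y$ is not central. The induction on $\dim\mathbf G$ concludes this case.

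*Second case: there is a smallest critical number $t_1>t_0$.* Put $s'=s_{t_1}$ and $\mathbf N=\exp\mathfrak g^{s'}_{\ge2}$. By (5.2), condition (4.1) holds. By Lemma 6, it suffices to prove the theorem for each good pair $(\mathbf S[a],\psi[a])$.

The form $a$ vanishes on $\mathfrak g^{s'}_{>2}$, so we view it as an element of $\mathfrak g^{s'}_{-2}$. Then $(s',a)$ is a frame for the new pair.

The part of $\mathfrak g^{s'}_2$ on which $y$ has eigenvalues $j\le0$ lies in $\mathfrak g^s_{\ge2}$. There $a$ agrees with $\psi$, hence with $\varphi$. Therefore $a-\varphi$ is a sum of eigenvectors of $y$ with negative eigenvalues. Acting by a cocharacter proportional to $y$, we see that
$$\varphi\text{ is a limit of }L(s')\text{-conjugates of }a.\tag{5.3}$$
Consequently either $\dim\mathbf Ga>\dim\mathbf G\varphi$, or $a\in\mathbf G\varphi$. In the former case the second induction applies.

Assume that $a\in\mathbf G\varphi$. The tangent space at $\varphi$ of $\mathbf G\varphi\cap\mathfrak g^{s'}_{-2}$ is contained in
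$$[\mathfrak g,\varphi]\cap\mathfrak g^{s'}_{-2}=[\mathfrak g^{s'}_0,\varphi].$$
So the orbit $L(s')\varphi$ is a neighborhood of $\varphi$ in the set of $F$-points of this intersection. By (5.3), $a$ is conjugate to $\varphi$ under $L(s')$.

After conjugation, the new pair has the frame $(h+t_1y,\varphi)$. Since $t_1>0$, (5.1) shows that it is in position $t_1$ for $(\varphi,h,y)$. The third induction applies.

This proves Theorem 2, and with it Theorem 1. ∎

## 6 Discrete spectrum

### 6.1 The Discrete Series Conjecture

For a unitary representation $\mathcal K$ on which $Z$ acts by a character, let $\mathcal K_{disc}$ be the closed span of its irreducible subrepresentations.

**Lemma 9.** *For such a representation $\mathcal K$ of $\tilde M$, one has $(i_M^G\mathcal K)_{disc}=i_M^G(\mathcal K_{disc})$.*

*Proof.* If $\sigma$ is irreducible and unitary, $i_M^G\sigma$ is a finite sum of irreducible representations. This gives one inclusion.

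The orthogonal of $\mathcal K_{disc}$ is a direct integral of multiples of irreducible representations $\sigma$, for a measure without atoms on the unitary dual of $M$. A given irreducible $\pi$ occurs in $i_M^G\sigma$ for only finitely many $\sigma$. Indeed, $\pi$ leaves finitely many choices for the cuspidal support of $\sigma$, or for its infinitesimal character if $F$ is archimedean. So the representation induced from this orthogonal does not contain $\pi$. ∎

Let $\Omega$ be a set of representatives of the unitary characters of $Z$ modulo the unramified ones. It is countable. Let $D_0$ be a Borel fundamental domain in $D$ for the finite kernel of $\chi\mapsto\chi_Z$.

**Theorem 3.** *Assume (A) or (B). For $\omega\in\Omega$, write $L^2(Y,\omega)_{disc}=\bigoplus_j\sigma_{\omega,j}$, a countable sum of irreducible representations. Then for every $\chi\in D$,*
$$L^2(X,\omega\chi_Z)_{disc}\simeq\bigoplus_j i_M^G(\sigma_{\omega,j}\otimes\chi).\tag{6.1}$$
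*With $d\chi$ a Haar measure on $D$,*
$$L^2(X)_{disc}\simeq\bigoplus_{\omega\in\Omega}\ \bigoplus_j\ \int^\oplus_{D_0}i_M^G(\sigma_{\omega,j}\otimes\chi)\,d\chi\ \simeq\ i_M^G\big(L^2(Y)_{disc}\big).\tag{6.2}$$
*In particular the Discrete Series Conjecture holds for $X$, with any parabolic subgroup having $M$ as a Levi factor and with the group $D$.*

*Proof.* Theorem 1 and Lemma 9 give (6.1). The map $(\omega,\chi)\mapsto\omega\chi_Z$ identifies $\Omega\times D_0$ with the unitary dual of $Z$ and preserves measure classes. By (2.1), this gives the first equivalence in (6.2).

Taking $\chi=1$ in Theorem 1, Lemma 9 also gives $L^2(X,\omega)_{disc}\simeq i_M^G(L^2(Y,\omega)_{disc})$ for every unitary $\omega$. Integration gives the second equivalence. ∎

**Corollary 1.** *Let $F$ be non-archimedean and let $J$ be a compact open subgroup of $G$. The dimension of $L^2(X,\omega)^J_{disc}$ does not change when $\omega$ is multiplied by a unitary unramified character.*

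*Proof.* The restriction to $J$ of the right side of (6.1) does not depend on $\chi$. ∎

### 6.2 The Plancherel decomposition

Two decomposition theorems can be combined with Theorem 3. Each provides an equivariant surjection onto $L^2(X)$ from the sum of the spaces $L^2(X_\Theta)_{disc}$, where $X_\Theta$ runs through the finitely many boundary degenerations.

The first concerns wavefront spherical varieties of split $p$-adic groups, in the setting of [SV] (Theorem 11.1.2 and Corollary 11.6.2 there). It assumes the Discrete Series Conjecture for the $X_\Theta$, which Theorem 3 supplies.

The second is the main theorem of [DKKS], for algebraic unimodular real spherical spaces. Let us check that their degenerations $\mathbf X_\Theta=\mathbf G/\mathbf H$, which are unimodular, satisfy our hypotheses.

The group $\mathbf H^0$ fixes a nonzero vector in $\bigwedge^{top}\mathfrak h\subset\bigwedge\mathfrak g$, and it is normal in the stabilizer of this vector. So $\mathbf X_\Theta$ is quasi-affine. By the local structure theorem ([DKKS], Section 2), a general point has the form $ulx$, where $u$ lies in the unipotent radical of a minimal parabolic subgroup and $l$ centralizes a maximal split torus $\mathbf A$ of that subgroup. The automorphisms defining the discrete spectrum are of the form $ulx\mapsto ualx$, with $a\in\mathbf A$. They preserve the general orbits of a Borel subgroup contained in this parabolic subgroup. This is (B).

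Thus the description known for symmetric spaces extends to both settings.

**Corollary 2.** *In these two settings, let $M_\Theta$ and $Y_\Theta$ be attached to $X_\Theta$ as in Section 3.3. There is a $G$-equivariant surjection*
$$\bigoplus_\Theta i_{M_\Theta}^G\big(L^2(Y_\Theta)_{disc}\big)\longrightarrow L^2(X).$$

### 6.3 An example

Let $n<m$ and $\mathbf X=\mathrm{GL}_{n+m}/(\mathrm{SL}_n\times\mathrm{GL}_m)$, with $\mathbf Z=\mathrm{GL}_n/\mathrm{SL}_n$. This variety is affine, so it is not parabolically induced.

The stabilizer of a general covector projects onto the group of matrices $\mathrm{diag}(t,t,g)$, with $t\in\mathrm{GL}_n$ diagonal and $g\in\mathrm{GL}_{m-n}$. Its intersection with $\mathbf G$ is given by $\det t=1$. So $\kappa(\mathfrak z)$ is spanned by $\mathrm{diag}(1_{2n},0_{m-n})$, and $\mathbf M=\mathrm{GL}_{2n}\times\mathrm{GL}_{m-n}$. For trivial $\omega$ and $\chi$, Theorem 1 reads
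$$L^2\big(\mathrm{GL}_{n+m}/\mathrm{GL}_n\times\mathrm{GL}_m\big)\simeq i_M^G\Big(L^2\big(\mathrm{GL}_{2n}/\mathrm{GL}_n\times\mathrm{GL}_n\big)\boxtimes1\Big).$$
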